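\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tor}{Tor}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{rmk}[1]{\par\medskip\noindent\textbf{#1.}\ }{\par\medskip}
\newcommand{\itm}[1]{\par\smallskip\noindent\textup{(#1)}\ }
\title[Fundamental groups under Ricci curvature and diameter bounds]{A Characterization of Fundamental Groups under a Lower Ricci Curvature Bound and a Diameter Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which families of groups consist of fundamental groups of compact manifolds with a common dimension, lower Ricci curvature bound and upper diameter bound. They are exactly the families obtained from finitely many finitely presented groups $G$, each with a finitely generated nilpotent normal subgroup $H$, by dividing by normal subgroups of $G$ contained in $H$. This extends the finiteness theorem of Kapovitch--Wilking to torsion, and shows that there is no further restriction. As applications, we confirm their suspicion that the groups $\Z_p\rtimes_2\Z$ cannot be realized with uniform bounds, and we show that the Nilpotency Conjecture of Chen--Rong--Xu fails in every dimension $n\ge5$ if a uniform bound on the index is required.
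\end{abstract}

\maketitle

\section{Introduction}

Let $\M(n,d)$ denote the class of compact connected Riemannian $n$-manifolds $M$, without boundary, such that
$$\Ric_M\ge-(n-1),\qquad \diam(M)\le d.$$
We call a family of groups \emph{realizable} if there is one pair $(n,d)$ such that every member of the family is the fundamental group of some $M\in\M(n,d)$. A single group is realizable if and only if it is finitely presented, so curvature restricts only infinite families. If the volume is also bounded below, only finitely many groups occur (Anderson \cite{An1}). Without a volume bound, the basic restriction is the following theorem of Kapovitch--Wilking, which builds on \cite{FY}, \cite{CC} and \cite{CN}.

\begin{stmt}{Theorem 0.1 (\cite[Theorem 6]{KW})}
Given $n,d$, there are finitely many groups $\Lambda$, each with finitely many rational representations, with the following property. For $M\in\M(n,d)$, $\pi_1(M)$ has a nilpotent normal subgroup $N$, with a nilpotent basis of length $\le n-1$, such that $\pi_1(M)/N$ is one of the groups $\Lambda$. Moreover, $N/\Tor(N)$ has an invariant central series whose quotients, tensored with $\mathbb Q$, are among the given representations.
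\end{stmt}

Theorem 0.1 does not control the action on the torsion subgroup $\Tor(N)$, which can be arbitrarily large. The simplest test is the family $\Z_p\rtimes_\lambda\Z$, where $p$ is prime, $\Z_p=\Z/p\Z$, and the generator of $\Z$ acts by multiplication by $\lambda\in\Z_p^*$. All these groups satisfy the conclusion of Theorem 0.1. Kapovitch and Wilking suspected that those with $\lambda=2$ do not form a realizable family (see \cite[Example 7.4]{CRX}). Torsion is also the obstacle to a converse: a result of Wilking announced in \cite{KW} realizes the groups allowed by Theorem 0.1 only after dividing by a finite normal subgroup.

The same gap appears in the geometric approach to Milnor's problem, which asks whether a finitely presented group of subexponential growth is virtually nilpotent. Let $h(M)=\lim_{R\to\infty}R^{-1}\ln\vol B_R(\tilde x)$ be the volume entropy of $M$, where the balls are taken in the universal cover. Chen--Rong--Xu \cite{CRX} proved that a positive answer to Milnor's problem is equivalent to their Nilpotency Conjecture: if $M\in\M(n,d)$ and $h(M)<\epsilon(n,d)$, then $\pi_1(M)$ is virtually nilpotent. They also asked for a uniform version.

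\begin{rmk}{Problem 0.2 (\cite[Problem 7.1]{CRX})}
Are there $\epsilon(n,d),w(n,d)>0$ such that $\pi_1(M)$ has a nilpotent subgroup of index $\le w(n,d)$ whenever $M\in\M(n,d)$ and $h(M)<\epsilon(n,d)$?
\end{rmk}

Assuming a positive answer to Milnor's problem, they obtained this for torsion free fundamental groups.

In this paper we determine all realizable families. A \emph{model} is a pair $(G,H)$, where $G$ is a finitely presented group and $H$ is a finitely generated nilpotent normal subgroup of $G$. To a model we attach the family
$$\mathcal Q(G,H)=\{G/K\ :\ K\lhd G,\ K\subseteq H\}.$$
Our main result is the following.

\begin{stmt}{Theorem 0.3}
A family of groups is realizable if and only if, up to isomorphism, it is contained in $\mathcal Q(G_1,H_1)\cup\dots\cup\mathcal Q(G_k,H_k)$ for finitely many models $(G_i,H_i)$.
\end{stmt}

In Theorem 0.1, $\pi_1(M)$ maps onto one of finitely many groups, with nilpotent kernel. In Theorem 0.3, one of finitely many groups also maps onto $\pi_1(M)$, and the kernel of the composition is still nilpotent and finitely generated. Taking $N=H/K$ recovers Theorem 0.1, except for the explicit bound $n-1$.

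For the test family, the answer is arithmetic.

\begin{stmt}{Corollary 0.4}
A family $\{\Z_{p_i}\rtimes_{\lambda_i}\Z\}$ is realizable if and only if there is a monic polynomial $f\in\Z[x]$ with $f(0)=\pm1$ such that $f(\lambda_i)\equiv0 \bmod p_i$ for all $i$. In particular, for given $n,d$, only finitely many of the groups $\Z_p\rtimes_2\Z$ occur in $\M(n,d)$.
\end{stmt}

The realizable members of this family answer Problem 0.2 negatively, even under a two-sided bound on sectional curvature. Theorem 0.3 gives the index bound that does hold.

\begin{stmt}{Theorem 0.5}
\itm{0.5.1} For every $n\ge5$ there are $d>0$ and compact $n$-manifolds $M_i$ with
$$|\sec_{M_i}|\le1,\qquad \diam(M_i)\le d,\qquad h(M_i)=0,$$
such that the least index of a nilpotent subgroup of $\pi_1(M_i)$ tends to infinity.
\itm{0.5.2} Given $n,d$, there is $w(n,d)$ such that if $M\in\M(n,d)$ and $\pi_1(M)$ is virtually nilpotent, then $\pi_1(M)$ has a subgroup of index $\le w(n,d)$ whose commutator subgroup is nilpotent.
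\end{stmt}

\begin{rmk}{Remark 0.6}
All our results are unconditional, but we do not settle Milnor's problem. The groups in (0.5.1) are virtually abelian, and the Nilpotency Conjecture without an index bound remains open. By (0.5.2), \cite[Theorem 0.3]{CRX} and the Milnor--Wolf theorem (\cite{Mi}, \cite{Wo}), a positive answer to Milnor's problem is equivalent to a positive answer to Problem 0.2 with ``nilpotent'' replaced by ``nilpotent-by-abelian''.
\end{rmk}

We now describe the proof of Theorem 0.3, beginning with necessity. Give $\Z_p$ its word norm. Multiplication by $2$ maps a definite fraction of each ball into that ball, so it is compatible with volume comparison. Its defect is that its inverse is not uniformly Lipschitz. We therefore need a pointwise estimate. We prove that, along the interior of a minimal geodesic, the displacement of every deck transformation changes by a bounded factor, however small the displacement is (Lemma 3.1). This comes from applying the H\"older continuity theorem of Colding--Naber \cite{CN} to the mapping torus of the deck transformation. At a suitable base point, the estimate leads to the following integral version of Theorem 0.1.

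We say that a nilpotent group has \emph{cyclic length} $\le n$ if it has a central series with at most $n$ quotients, all cyclic. This property passes to subgroups and quotients, and it bounds both the nilpotency class and the number of generators by $n$.

\begin{stmt}{Theorem 0.7}
Given $n,d$, there is an integer $C$ such that for $M\in\M(n,d)$, the group $\Gamma=\pi_1(M)$ has a generating set $S$ with $|S|\le C$ and a nilpotent normal subgroup $N$ of cyclic length $\le n$ satisfying the following.
\itm{0.7.1} $\Gamma/N$ has a presentation with generators $S$ and relators of length $\le3$.
\itm{0.7.2} $N/[N,N]$ has a $\Gamma$-invariant filtration with at most $C$ successive quotients. Each quotient has a set of at most $C$ generators such that every $s\in S\cup S^{-1}$ sends each generator to a sum of at most $C$ generators.
\end{stmt}

For sufficiency we realize one abelian extension at a time. Fix a compact Riemannian $4$-manifold $B_0$ with fundamental group $\Lambda$. A group $\Gamma$ with an epimorphism to $\Lambda$ is called \emph{$\kappa$-bounded} if $\Gamma=\pi_1(B)$ for a compact manifold $B$ with
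$$4\le\dim B\le\kappa,\qquad \Ric_B\ge-\kappa,\qquad \diam(B)\le\kappa,$$
and the epimorphism is induced by a $\kappa$-Lipschitz map $B\to B_0$. A \emph{$\Lambda$-lattice} is a $\Lambda$-module that is free abelian of finite rank.

\begin{stmt}{Theorem 0.8}
Given $B_0$, $\kappa$ and a $\Lambda$-lattice $L$, there is $\kappa'$ with the following property. Let $1\to A\to\Gamma'\to\Gamma\to1$ be an extension in which $\Gamma$ is $\kappa$-bounded and $A$ is, as a $\Gamma$-module, a quotient of $L$. Then $\Gamma'$ is $\kappa'$-bounded.
\end{stmt}

If $A=L$, one can take a torus bundle over $B$ with small fibers. If $A$ has torsion, there is an obstruction in degree three. We remove it by drilling out submanifolds of codimension $\ge3$ until $B$ maps to a $2$-complex, with a loss of Ricci curvature that does not depend on the submanifolds (Lemma 5.1). This surgery is of the type used by Sha--Yang \cite{SY} and Anderson \cite{An2}; see also \cite{RT}. The closest earlier construction with large torsion is that of Bru\`e--Naber--Semola \cite{BNS}. They found manifolds of fixed dimension and positive Ricci curvature whose nilpotent fundamental groups are not uniformly virtually abelian.

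\medskip
The sections are arranged as follows.

Section 1 collects the known results that we use.

Section 2 derives Theorem 0.3 and Corollary 0.4 from Theorems 0.7 and 0.8.

Section 3 proves the displacement estimate and selects a base point.

Sections 4 and 5 prove Theorems 0.7 and 0.8.

Section 6 proves Theorem 0.5.

\section{Preliminaries}

\subsection*{a. Short loops}

Let $M\in\M(n,d)$, let $(\tilde M,\tilde o)\to(M,o)$ be the Riemannian universal cover, and let $\Gamma=\pi_1(M,o)$ act on $\tilde M$. Put
$$|g|=d(\tilde o,g\tilde o),\qquad \Gamma(r)=\{g\in\Gamma:|g|\le r\},\qquad \Gamma_r=\langle\Gamma(r)\rangle .$$
For a subgroup $N$, write $N(r)=N\cap\Gamma(r)$. For a subset $T$, write $T^k$ for the set of products of $k$ elements of $T$. Let $V(r)$ be the volume of an $r$-ball in hyperbolic $n$-space.

\begin{stmt}{Lemma 1.1}
\itm{1.1.1} $\Gamma$ is presented by the generators $\Gamma(2d)$ and the relations $ab=c$ that hold among them.
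\itm{1.1.2} For $0<r\le R$, any $T\subseteq\Gamma(R)$ is covered by at most $V(3R)/V(r/2)$ sets $\gamma\Gamma(r)$ with $\gamma\in T$.
\end{stmt}

Here (1.1.1) is due to Gromov (\cite[5.28]{Gr}), and (1.1.2) is the usual packing consequence of Bishop--Gromov volume comparison. We use the generalized Margulis lemma in the following form.

\begin{stmt}{Theorem 1.2 (\cite[Theorem 1]{KW})}
There are $\epsilon(n)>0$ and an integer $c(n)$ such that for $r\le\epsilon(n)$, the group $\Gamma_r$ has a nilpotent subgroup of index $\le c(n)$ and cyclic length $\le n$.
\end{stmt}

\subsection*{b. Almost splitting}

In the rest of this section, $M$ is any complete $n$-manifold with $\Ric_M\ge-(n-1)$. We use the usual pointed Gromov--Hausdorff distance, for which $(X,x)$ and $(X,y)$ are at distance $\le d(x,y)$. A point $x\in M$ is \emph{$(j,\epsilon)$-split at scale $r$} if $r\le\epsilon$ and $(r^{-1}M,x)$ is $\epsilon$-close to $(\R^j\times Z,(0,z))$ for some pointed proper length space $(Z,z)$.

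\begin{stmt}{Theorem 1.3 (\cite{CC})}
\itm{1.3.1} A pointed limit of complete $n$-manifolds with $\Ric\ge-\epsilon_i\to0$ splits isometrically along any line that it contains.
\itm{1.3.2} Given $n,\epsilon$, there is $\epsilon'>0$ such that if $x$ is $(j,\epsilon')$-split at scale $r$, then the points that are $(j,\epsilon)$-split at all scales $\le r$ fill at least half the volume of $B_r(x)$.
\end{stmt}

Statement (1.3.2) is the standard propagation of splitting. The hypothesis gives harmonic splitting functions on a ball much larger than $B_r(x)$. By the weak $(1,1)$ inequality, they remain splitting functions on all smaller balls about half of the points of $B_r(x)$, and this implies almost splitting at those points. See \cite[Lemma 1.21]{ChN} and \cite[Lemmas 1.4 and 2.1]{KW}.

\subsection*{c. The interior of minimal geodesics}

Balls below carry the restricted metric.

\begin{stmt}{Theorem 1.4 (\cite[Theorem 1.1]{CN})}
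There are $\alpha(n),C(n),r(n)>0$ such that if $c:[0,1]\to M$ is a unit speed minimal geodesic, $s,t\in(\frac14,\frac34)$ and $r<r(n)$, then
$$d_{GH}\big(B_r(c(s)),B_r(c(t))\big)\le C(n)\,r\,|s-t|^{\alpha(n)}.$$
\end{stmt}

For $0<\delta\le\frac14$, call $(x,y)$ a \emph{$\delta$-interior pair} if $x=c(\delta\ell)$ and $y=c((1-\delta)\ell)$ for some unit speed minimal geodesic $c:[0,\ell]\to M$ with $\ell>0$. The segment from $x$ to $y$ is then unique, and $\ell\le2d(x,y)$. Most pairs are interior (compare \cite[Appendix A]{CN}).

\begin{stmt}{Lemma 1.5}
Let $B=B_R(o)\subseteq M$. The pairs in $B\times B$ that are not $\delta$-interior have measure at most $C(n,R)\,\delta\,\vol(B)^2$.
\end{stmt}

\begin{proof}
Let $B'=B_{R/(1+2\delta)}(o)$, so that $\vol B'\ge(1-C\delta)\vol B$. Almost every $(a,b)\in B'\times B'$ is joined by a unique minimal geodesic, which determines a $\delta$-interior pair $(x,y)\in B\times B$. Factor this map as $(a,b)\mapsto(a,y)\mapsto(x,y)$. Each step fixes one point and contracts the other radially towards it, by a constant ratio in $[1-2\delta,1]$. By Bishop's inequality and Fubini's theorem, each step multiplies measure by at least $1-C\delta$.
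\end{proof}

\section{Proofs of Theorem 0.3 and Corollary 0.4 by Assuming Theorems 0.7 and 0.8}

We write $N_{(1)}=N$ and $N_{(j+1)}=[N,N_{(j)}]$ for the lower central series. A two-sided ideal $J\subseteq\Z\Lambda$ is called \emph{cofinite} if the additive group of $\Z\Lambda/J$ is finitely generated.

\begin{stmt}{Lemma 2.1}
Let $\Lambda$ be a finitely generated group.
\itm{2.1.1} Every power of a cofinite ideal $J\subseteq\Z\Lambda$ is cofinite.
\itm{2.1.2} A $\Lambda$-module $A$ that is finitely generated as an abelian group is a quotient of a $\Lambda$-lattice.
\end{stmt}

\begin{proof}
(2.1.1) The ring $\Z\Lambda/J$ is finitely presented, by its additive relations and multiplication table. Since $\Z\Lambda$ is a finitely generated ring, $J$ is finitely generated as a two-sided ideal. Hence $J/J^2$ is a finitely generated bimodule over $\Z\Lambda/J$, and so a finitely generated abelian group. Finally, $J^a/J^{a+1}$ is a quotient of $(J/J^2)^{\otimes a}$.

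(2.1.2) Let $a=|\Tor(A)|$. Then $A$ embeds in $A/\Tor(A)\oplus A/aA$. The finite module $A/aA$ is a quotient of the permutation lattice $P$ whose basis is the set $A/aA$. The preimage of $A$ in $A/\Tor(A)\oplus P$ is the required lattice.
\end{proof}

\begin{proof}[Proof of Theorem 0.3]
\emph{Necessity.} For each $M\in\M(n,d)$, order the sets of generators given by Theorem 0.7. Record the number $|S|$, the relators in (0.7.1), and the integer matrices by which $S\cup S^{-1}$ acts in (0.7.2). There are finitely many possible records. It suffices to find one model for all the groups $\Gamma_i\rhd N_i$ that share a given record.

These groups are quotients of one free group $F$ on $|S|$ letters, and the compositions $F\to\Gamma_i/N_i$ all have the same kernel. Let $\Lambda$ be the common quotient. Let $G$ be the image of $F$ in $\prod_i\Gamma_i$, and put $H=G\cap\prod_iN_i$. Then $G/H=\Lambda$, the group $H$ is nilpotent of class $\le n$, and the kernel of each projection $G\to\Gamma_i$ lies in $H$. We must show that $H$ is finitely generated and $G$ is finitely presented.

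Let $\mathcal R$ be the free associative ring on symbols for the generators and their inverses. It maps onto $\Z\Lambda$. The recorded matrices define a homomorphism from $\mathcal R$ to a finite product of matrix rings over $\Z$. Let $J\subseteq\Z\Lambda$ be the image of its kernel. Then $J$ is cofinite and annihilates every quotient in (0.7.2), for every $i$. Thus $J^C$ annihilates every $N_i/[N_i,N_i]$.

By (2.1.1), the $\Lambda$-module $W=(\Z\Lambda/J^C)^{\oplus n}$ is a finitely generated abelian group, and it maps onto every $N_i/[N_i,N_i]$. Iterated commutators then give epimorphisms of $\Lambda$-modules
$$W^{\otimes j}\longrightarrow (N_i)_{(j)}/(N_i)_{(j+1)},$$
where $\Lambda$ acts diagonally on the tensor power. The annihilator $J_j$ of $W^{\otimes j}$ is cofinite and independent of $i$.

Put $H_j=G\cap\prod_i(N_i)_{(j)}$, so that $H_1=H$ and $H_{n+1}=1$. The module $H_j/H_{j+1}$ embeds in $\prod_i (N_i)_{(j)}/(N_i)_{(j+1)}$, so $J_j$ annihilates it. Suppose that $G/H_j$ is finitely presented, as it is for $j=1$. Since $G$ is finitely generated, $H_j$ is the normal closure of a finite set. Hence $H_j/H_{j+1}$ is a finitely generated module over $\Z\Lambda/J_j$, and so a finitely generated abelian group. Consequently $G/H_{j+1}$ is finitely presented. By induction, $(G,H)$ is a model.

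\emph{Sufficiency.} Let $(G,H)$ be a model. The group $\Lambda=G/H$ is finitely presented, so it is the fundamental group of a compact $4$-manifold $B_0$. In particular it is $\kappa_1$-bounded for some $\kappa_1$. By (2.1.2), choose $\Lambda$-lattices
\begin{equation*}
L_j\twoheadrightarrow H_{(j)}/H_{(j+1)}.\tag{2.2}
\end{equation*}
Let $\Gamma=G/K$ and $N=H/K$. Then $\Gamma/N_{(j+1)}$ is an extension of $\Gamma/N_{(j)}$ by a quotient of $L_j$. Applying Theorem 0.8 once for each $j$ up to the class of $H$, we find that $\Gamma$ is $\kappa$-bounded, with $\kappa$ independent of $K$.

For finitely many models we take the largest $\kappa$. Products with round spheres of dimension $\ge2$ make all the dimensions equal, and one rescaling then puts all the manifolds in a single class $\M(n,d)$.
\end{proof}

\begin{proof}[Proof of Corollary 0.4]
Given $f$, let $H=\Z[x]/(f)$. This is a finitely generated abelian group on which $x$ acts invertibly. Put $G=H\rtimes_x\Z$. Evaluation at $\lambda_i$ shows that $\Z_{p_i}\rtimes_{\lambda_i}\Z\in\mathcal Q(G,H)$.

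For the converse, it suffices to find $f$ for the groups $\Gamma=\Z_p\rtimes_\lambda\langle t\rangle$ lying in one family $\mathcal Q(G,H)$. Write $\Gamma=G/K$, $N=H/K$ and $\Lambda=G/H=\Gamma/N$.

If $\Z_p\not\subseteq N$, then the fixed virtually cyclic group $\Lambda$ has an element of order $p$. This happens for only finitely many $p$, and for these we use $x^{p-1}-1$.

If $\Z_p\subseteq N$, then $\Lambda$ is cyclic, and the image $\bar t$ of $t$ is one of its finitely many generators. The group $\Z_p$ embeds equivariantly in some $N_{(j)}/N_{(j+1)}$, which is a quotient of the lattice $L_j$ in (2.2). So $\lambda$ is a root mod $p$ of the characteristic polynomial of $\bar t$ on $L_j$, which is monic with constant term $\pm1$.

Let $f$ be the product of these finitely many polynomials. For the last assertion, note that $f(2)$ is odd, hence nonzero, and so has finitely many prime divisors.
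\end{proof}

\section{Displacement Functions and the Choice of a Base Point}

The following estimate is the main geometric input for Theorem 0.7.

\begin{stmt}{Lemma 3.1}
Given $n,\delta,R$, there is $\mu$ with the following property. Let $M$ be a complete $n$-manifold with $\Ric_M\ge-(n-1)$, and let $(x,y)$ be a $\delta$-interior pair with $d(x,y)\le R$. Let $\tilde x,\tilde y\in\tilde M$ be the endpoints of a lift of the segment from $x$ to $y$. Then
$$d(\tilde y,g\tilde y)\le\mu\, d(\tilde x,g\tilde x)\qquad\text{for all } g\in\pi_1(M).$$
\end{stmt}

\begin{proof}
Write $d_g(z)=d(z,gz)$, which is $2$-Lipschitz in $z$. We claim that there is $\eta(n)>0$ such that, whenever a unit speed geodesic $c:[0,1]\to\tilde M$ projects to a minimal geodesic,
$$d_g(c(t))\le8\,d_g(c(\tfrac12))\qquad\text{for } |t-\tfrac12|\le\eta .$$

The claim implies the lemma. Let $\ell\le2R$ be the length of the extended geodesic through $x$ and $y$, and put $\ell'=\min\{1,2\delta\ell\}$. Every point between $\tilde x$ and $\tilde y$ is the midpoint of a subsegment of length $\ell'$. The claim applies to this subsegment after scaling up the metric. At most $1+\ell/(\eta\ell')$ applications lead from $\tilde x$ to $\tilde y$, and this number is bounded in terms of $n,\delta,R$.

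Suppose that the claim fails. Then there are $M_i,c_i,g_i$ and $t_i\to\frac12$ with
$$d_{g_i}(c_i(t_i))>8\rho_i,\qquad \rho_i=d_{g_i}(c_i(\tfrac12))>0 .$$
Since $7\rho_i\le2|t_i-\frac12|$, we have $\rho_i\to0$. Define
$$P_i=\tilde M_i\times\R,\qquad \sigma_i(z,u)=(g_iz,u+2\rho_i),\qquad Q_i=P_i/\langle\sigma_i\rangle .$$
Both $P_i$ and $Q_i$ are complete $(n+1)$-manifolds with $\Ric\ge-n$. Both have $1$-Lipschitz projections to $M_i$, so the curve $(c_i,0)$ is minimal in both.

Let $X_i,Y_i\subseteq P_i$ be the closed $\rho_i$-balls about $(c_i(\frac12),0)$ and $(c_i(t_i),0)$. Let $\bar X_i,\bar Y_i\subseteq Q_i$ be their images, which are again closed $\rho_i$-balls. Theorem 1.4 gives
$$d_{GH}(X_i,Y_i)=o(\rho_i),\qquad d_{GH}(\bar X_i,\bar Y_i)=o(\rho_i).$$

Every nontrivial power $\sigma_i^k$ moves each point of $Y_i$ by at least $4\rho_i$. For $|k|\ge2$ this is seen in the $\R$-coordinate. For $|k|=1$ it holds because $d_{g_i}\ge6\rho_i$ within distance $\rho_i$ of $c_i(t_i)$. Since $\diam Y_i\le2\rho_i$, the projection $Y_i\to\bar Y_i$ is an isometry.

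After rescaling by $\rho_i^{-1}$ and passing to a subsequence, all four balls therefore converge to the same compact metric space $Z$. The projections $X_i\to\bar X_i$ subconverge to a surjective $1$-Lipschitz map $Z\to Z$. Such a map is an isometry (\cite[Theorem 1.6.15]{BBI}).

However, the two points $(c_i(\frac12),\pm\rho_i)\in X_i$ are at distance $2\rho_i$. Their images in $Q_i$ are at distance $\le\rho_i$, because $\sigma_i(c_i(\frac12),-\rho_i)=(g_ic_i(\frac12),\rho_i)$. This is a contradiction.
\end{proof}

Next we choose the base point. A \emph{dyadic scale} is a number $2^{-i}$ with $i\ge0$ an integer. The induction on Euclidean factors below follows the idea of the proof of finite generation in \cite[Section 2]{KW}; see also \cite{Ja}.

\begin{stmt}{Lemma 3.2}
Given $n,d$ and an integer $k\ge4$, there are an integer $C_1$ and $\delta_1>0$ such that every $M\in\M(n,d)$ has a point $o$ with the following properties.
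\itm{3.2.1} The points $y$ for which $(o,y)$ is $\delta_1$-interior fill at least half the volume of $M$.
\itm{3.2.2} At $o$, we have $\Gamma(r)\subseteq\Gamma(2r/k)^k$ for all but at most $C_1$ dyadic scales $r$.
\end{stmt}

\begin{proof}
Let $e(x,r)$ be the pointed Gromov--Hausdorff distance from $(r^{-1}M,x)$ to the nearest of the spaces $(\R^j,0)$, $0\le j\le n$. Note that $e(y,r)\le e(x,r)+d(x,y)/r$.

\smallskip
\emph{Step 1. There is $\tau=\tau(n,k)>0$ such that the inclusion in (3.2.2) holds whenever $r\le\tau$ and $e(o,r)\le(n+2)\tau$.}

Otherwise there are $r_i\to0$ and $g_i\in\Gamma_i(r_i)\setminus\Gamma_i(2r_i/k)^k$ such that $(r_i^{-1}M_i,o_i)\to(\R^j,0)$. We may assume that $(r_i^{-1}\tilde M_i,\tilde o_i)\to(Y,y)$, that $g_i\tilde o_i\to z$, and that the covering maps converge to a submetry $\pi:Y\to\R^j$.

Each coordinate axis lifts to a line through $y$, along which $Y$ splits as $\R\times Y'$. The corresponding coordinate of $\pi$ is $1$-Lipschitz and agrees with the $\R$-coordinate on the line, so it agrees with it everywhere. Hence $\pi^{-1}(0)$ is convex.

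Divide a segment from $y$ to $z$ into $k$ pieces of length $\le1/k$. The division points lie in $\pi^{-1}(0)$, so they are limits of points of the orbits $\Gamma_i\tilde o_i$. Thus $g_i\in\Gamma_i(2r_i/k)^k$ for large $i$, a contradiction.

\smallskip
\emph{Step 2. Given $j\le n$ and $\epsilon>0$, there are $\epsilon_*,c>0$ with the following property. If $x$ is $(j,\epsilon_*)$-split at scale $s$ and $e(x,s)>\tau$, then the points that are $(j+1,\epsilon)$-split at all scales $\le cs$ fill at least a fraction $c$ of the volume of $B_{2s}(x)$.}

Consider a sequence of counterexamples with $\epsilon_*,c\to0$. Then $(s_i^{-1}M_i,x_i)$ subconverges to some $(\R^j\times Z,(0,z))$, where $Z$ is not a point. Let $z'\in B_1(z)$ be an interior point of a segment in $Z$. A tangent cone at $(0,z')$ has the form $\R^j\times Z'$, where $Z'$ contains a line. By (1.3.1) it splits off $\R^{j+1}$.

Take $\epsilon'$ from (1.3.2). There is then a fixed $\lambda\in(0,1)$ such that, for large $i$, some point of $B_{s_i}(x_i)$ is $(j+1,\epsilon')$-split at scale $\lambda s_i$. Now (1.3.2) and volume comparison give a contradiction.

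\smallskip
\emph{Step 3. A definite fraction of the points of $M$ satisfy (3.2.2).}

Limit spaces have Hausdorff dimension $\le n$. So we can choose $\epsilon_{n+1}$ such that no point is $(n+1,\epsilon_{n+1})$-split at any scale. For $j=n,\dots,0$, let $\epsilon_j<1$ be the constant $\epsilon_*$ given by Step 2 for $\epsilon=\epsilon_{j+1}$.

We construct sets $E_j\subseteq M$ with $\vol E_j\ge c_j\vol M$ such that each $x\in E_j$ has a number $\rho\in[0,1)$ satisfying:
\begin{itemize}
\item[(i)] $x$ is $(j,\epsilon_j)$-split at all scales in $(0,\rho]$;
\item[(ii)] $e(x,r)\le(j+1)\tau$ for all but at most $b_j$ dyadic scales $r>\rho$.
\end{itemize}
Here $c_j>0$ and $b_j$ depend only on $n$ and $k$. Start with $E_0=M$ and $\rho=\epsilon_0$.

Let $x\in E_j$. If $e(x,r)\le\tau$ for all dyadic $r\le\rho$, put $x$ in $E_{j+1}$ with the new value $\rho=0$. Otherwise, let $s(x)$ be the largest dyadic scale $\le\rho$ at which $e(x,\cdot)>\tau$.

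By the Vitali covering lemma, there are disjoint balls $B_{2s(x)}(x)$ whose five-fold enlargements cover the points of this second kind. From each of these balls, put into $E_{j+1}$ the points $y$ given by Step 2, with the new value $\rho=cs(x)$. They satisfy (i). They also satisfy (ii): for $r\ge2s(x)/\tau$ we have $e(y,r)\le e(x,r)+\tau$, and only boundedly many dyadic scales lie between $cs(x)$ and $2s(x)/\tau$. By volume comparison, $\vol E_{j+1}$ is at least a definite fraction of $\vol E_j$.

On $E_{n+1}$, condition (i) forces $\rho=0$. By (ii) and Step 1, every point of $E_{n+1}$ satisfies (3.2.2).

\smallskip
Finally, by Lemma 1.5 and Fubini's theorem, the points that violate (3.2.1) have volume at most $C(n,d)\delta_1\vol M$. For small $\delta_1$ they do not cover $E_{n+1}$.
\end{proof}

At such a point, Lemma 3.1 controls conjugation.

\begin{stmt}{Lemma 3.3}
Given $n,d,\delta_1$ and $m$, there is $\mu(m)$ with the following property. Let $M\in\M(n,d)$, let $o$ satisfy (3.2.1), and let $U\subseteq\Gamma$ be a subgroup such that $\Gamma(5d)$ meets at most $m$ cosets of $U$. Then every coset $\gamma U$ with $\gamma\in\Gamma(2d)$ contains an element $s$ such that
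$$|sgs^{-1}|\le\mu(m)\,|g|\qquad\text{for all } g\in U .$$
\end{stmt}

\begin{proof}
Since $\Gamma(5d)$ is symmetric, it meets equally many left and right cosets. Let $\bar M=U\backslash\tilde M$, and let $\bar o,\bar o'\in\bar M$ be the images of $\tilde o$ and $\gamma^{-1}\tilde o$. The ball $B_{4d}(\tilde o)$ is covered by the Dirichlet domains of the points of $\Gamma(5d)\tilde o$. Hence $B=B_{4d}(\bar o)$ has volume at most $m\vol M$.

Lift the segments in (3.2.1) to $\bar M$, starting at $\bar o$ and at $\bar o'$. Their endpoints form sets $Y,Y'\subseteq B$, each of volume at least $\vol(B)/2m$. By Lemma 1.5, some $(y,y')\in Y\times Y'$ is $\delta$-interior in $\bar M$, where $\delta=\delta(n,d,m)$. Lifts of minimal geodesics are minimal, so $(\bar o,y)$ and $(y',\bar o')$ are $\delta_1$-interior in $\bar M$.

The broken geodesic through $\bar o,y,y',\bar o'$ lifts to a path from $\tilde o$ to $u\gamma^{-1}\tilde o$, for some $u\in U$. Put $s=\gamma u^{-1}$. Then $|sgs^{-1}|$ is the displacement of $g$ at the endpoint $s^{-1}\tilde o$ of this path. Since $\pi_1(\bar M)=U$, three applications of Lemma 3.1 in $\bar M$ give the result.
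\end{proof}

\section{Proof of Theorem 0.7}

A normal subgroup like our $N$ is already provided by \cite[Theorem 5]{KW}. We construct it again because we need it to be adapted to the base point of Lemma 3.2.

\begin{proof}[Proof of Theorem 0.7]
Let $c(n)$ be as in Theorem 1.2. In a group with $n+c(n)$ generators, the intersection of all subgroups of index $\le c(n)$ has index at most some $\nu=\nu(n)$. Apply Lemma 3.2 with $k=8\nu$ to obtain $o$, $C_1$ and $\delta_1$. Call a dyadic scale $r$ \emph{good} if $\Gamma(r)\subseteq\Gamma(r/4\nu)^k$. At most $C_1$ dyadic scales are not good, and $\Gamma_r=\Gamma_{r/2}$ for every good $r$.

\smallskip
\emph{The subgroup $N$.} Fix a dyadic scale $R_0\le\min\{\epsilon(n),d\}$. Given $R_i$, choose an integer $q_i\ge1$ and define $R_{i+1}$ so that
$$m_i=\nu\,\frac{V(15d)}{V(R_i/2)},\qquad 2^{q_i}\ge\mu(m_i),\qquad R_{i+1}=2^{-q_i}R_i .$$
These sequences depend only on $n$ and $d$. For some $i\le C_1$, all dyadic scales in $(R_{i+1},R_i]$ are good. Put $R=R_i$, $r_0=R_{i+1}$, $q=q_i$ and $m=m_i$. Then $q$ and $m$ are bounded in terms of $n,d$.

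Let $U=\Gamma_R=\Gamma_{r_0}$. By (1.1.2), $\Gamma(5d)$ meets at most $m/\nu$ cosets of $U$. By Lemma 3.3, for each $\gamma\in\Gamma(2d)$ there is $s\in\gamma U$ with $s\Gamma(r_0)s^{-1}\subseteq\Gamma(R)$. Hence $\gamma U\gamma^{-1}\subseteq U$. Since $\Gamma(2d)$ is a symmetric generating set, $U$ is normal in $\Gamma$.

By Theorem 1.2, $U$ is generated by $n+c(n)$ elements. Let $N$ be the intersection of its subgroups of index $\le c(n)$. Then $N$ is nilpotent of cyclic length $\le n$, and $[U:N]\le\nu$. It is characteristic in $U$, hence normal in $\Gamma$. Moreover, $\Gamma(5d)$ meets at most $m$ cosets of $N$.

\smallskip
\emph{Good scales for $N$.} Let $r\le R$ be good. The subgroup $N\cap\Gamma_{r/4\nu}$ has index $\le\nu$ in $\Gamma_{r/4\nu}$. So it has a transversal that contains $e$ and consists of products of fewer than $\nu$ elements of $\Gamma(r/4\nu)$.

Suppose that $u_1\cdots u_l\in N$, with all $u_a\in\Gamma(r/4\nu)$. Let $v_a$ be the representative of $u_1\cdots u_a$, so that $v_0=v_l=e$. Then
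$$u_1\cdots u_l=\prod_{a=1}^l v_{a-1}u_av_a^{-1},\qquad v_{a-1}u_av_a^{-1}\in N(r/2).$$
Taking $l=k$ gives
\begin{equation*}
N(r)\subseteq N(r/2)^k\qquad\text{for every good } r\le R.\tag{4.1}
\end{equation*}
Taking $r=R$ and arbitrary $l$ shows that $N(R)$ generates $N$. By (4.1), so does $N(r_0)$.

\smallskip
\emph{Proof of (0.7.1).} Apply Lemma 3.3 to $N$. In each coset of $N$ that meets $\Gamma(2d)$, choose one element $s$ such that
\begin{equation*}
|sgs^{-1}|\le2^q|g|\qquad\text{for all } g\in N.\tag{4.2}
\end{equation*}
Let $S_0$ be the set of these elements. Let $S$ consist of $S_0$ and at most $n$ generators of $N$. Then $S$ generates $\Gamma$, and $|S|\le m+n$.

Let $\Lambda'$ be the group with generators $S_0$ and with all the relations $ab=c$ that hold among them modulo $N$. By (1.1.1), there is an epimorphism $\Gamma\to\Lambda'$ sending each element of $\Gamma(2d)$ to the representative of its coset. It kills $N(2d)$, which generates $N$. Hence $\Lambda'=\Gamma/N$. Adding the remaining elements of $S$ as generators, with relators of length one, proves (0.7.1).

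\smallskip
\emph{Proof of (0.7.2).} Let $A=N/[N,N]$, and let $A_r\subseteq A$ be generated by the image of $N(r)$. Every element of $S\cup S^{-1}$ is congruent modulo $N$ to an element of $S_0$, so we need only consider the action of $S_0$.

Call a dyadic scale $r\le r_0$ \emph{stable} if $2r,4r,\dots,2^qr$ are all good. Then $r_0$ is stable, and at most $C_1q$ dyadic scales below it are not. For stable $r$ and $s\in S_0$, (4.2) and (4.1) give
\begin{equation*}
sN(r)s^{-1}\subseteq N(2^qr)\subseteq N(r)^{k^q}.\tag{4.3}
\end{equation*}
In particular, $A_r$ is $\Gamma$-invariant.

List the stable scales as $r_0>r_1>\cdots$. Then $A=A_{r_0}\supseteq A_{r_1}\supseteq\cdots$, and $A_{r_a}=0$ for large $a$ because $\Gamma$ is discrete. If $r_{a+1}=r_a/2$, then $r_a$ is good, and $A_{r_a}=A_{r_{a+1}}$ by (4.1). Hence at most $C_1q$ of the quotients $A_{r_a}/A_{r_{a+1}}$ are nonzero.

The image of $N(r_a)$ generates $A_{r_a}/A_{r_{a+1}}$. Since $r_a\le1$ and $r_a/r_{a+1}\le2^{C_1q+1}$, statement (1.1.2) with $T=N(r_a)$ bounds the cardinality of this image in terms of $n,d$. By (4.3), every $s\in S_0$ sends each element of this image to a sum of $k^q$ such elements.
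\end{proof}

\section{Proof of Theorem 0.8}

The drilling lemma below glues in the Riemannian Schwarzschild metric, as in \cite{An2}. The gluing error is large, but it is concentrated near a submanifold, and a small conformal change removes it. The use of a conformal change to turn such an error into a weighted Ricci bound is taken from \cite{CMT}. The passage from a weight to a warped product with a small sphere is as in \cite{Lo}.

\begin{stmt}{Lemma 5.1}
Let $(B^m,g)$ be compact with $\Ric_B\ge-\kappa$, where $\kappa\ge0$. Let $\Sigma\subset B$ be a nonempty closed submanifold, not necessarily connected, of codimension $q\ge3$ and with trivial normal bundle. Let $W$ be the complement of an open tubular neighborhood of $\Sigma$. Then
$$B'=\partial(W\times D^2)\times S^2$$
has a metric with $\Ric_{B'}\ge-\kappa-1$ and $\diam(B')\le\diam(B)+1$, for which the projection $B'\to W\subset B$ is homotopic to a $2$-Lipschitz map. Both $B'\to W$ and $W\to B$ induce isomorphisms on $\pi_1$, and $B'\to W$ has a section.
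\end{stmt}

\begin{proof}
The manifold $X=\partial(W\times D^2)$ is obtained from $W\times S^1$ by collapsing the circles over $\partial W$. The last sentence of the lemma follows from this description, van Kampen's theorem and $q\ge3$.

Let $r=d(\cdot,\Sigma)$. An orthonormal framing and the normal exponential map identify a fixed tube about $\Sigma$ with an open subset of $\Sigma\times\R^q$. Let $g_0=g_\Sigma+g_{\R^q}$ on this tube. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

We will choose parameters $r_0,a,\rho,\epsilon,\sigma$, in this order. Constants $C$ may depend on $(B,g)$ and $\Sigma$, but not on these parameters.

\smallskip
\emph{Step 1: flattening the normal discs.} For $\rho\ll r_0$, put $g_1=g_0+\chi(r/\rho)(g-g_0)$, which equals $g$ for $r\ge2\rho$. Since $|g-g_0|\le Cr$, we have $|g_1-g_0|\le Cr$ and $|g_1-g|\le C\rho$. In fixed coordinates, the first derivatives of $g_1$ are bounded by $C$, and the second derivatives by $C/\rho$. Thus, on the tube,
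$$\Ric_{g_1}\ge-C/\rho,\qquad \Delta r^2\ge2q-Cr,\qquad |\nabla r|=1 .$$
The last identity holds by the Gauss lemma for $g$ and $g_0$. Fix $r_0\le\frac18$ so small that $\{r\le2r_0\}$ lies in the tube and $Cr_0\le\frac12$.

\smallskip
\emph{Step 2: collapsing a circle.} For $\epsilon\ll\rho$, take $W=\{r\ge\epsilon\}$. Let $\theta$ be a coordinate on $S^1$ of period $4\pi\epsilon/(q-2)$. On $W\times S^1$, put $g_2=g_1+d\theta^2$ where $r\ge\rho$, and
$$g_2=g_\Sigma+\frac{dr^2}{v}+r^2g_{S^{q-1}}+v\,d\theta^2,\qquad v=1-\big(1-\chi(2r/\rho)\big)\Big(\frac\epsilon r\Big)^{q-2},$$
where $r\le\rho$.

For $r\le\rho/2$, this is the product of $\Sigma$ with the Ricci flat Schwarzschild metric. The period of $\theta$ is $4\pi/v'(\epsilon)$, so the circle closes up smoothly at $r=\epsilon$. Thus $g_2$ is a smooth metric on $X$, and $r$ is smooth on the part of $X$ over the tube. On $\rho/2\le r\le\rho$, the coefficients of $g_2$ converge smoothly to those of $g_0+d\theta^2$ as $\epsilon\to0$. Hence, for small $\epsilon$,
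\begin{equation*}
\Ric_{g_2}\ge-C/\rho\ \text{ on }\{r\le2\rho\},\qquad \Ric_{g_2}\ge-\kappa\ \text{ elsewhere}.\tag{5.2}
\end{equation*}

In the Schwarzschild region, $\Delta r^2=2q-4+4v$ and $|\nabla r|^2=v\le1$. Combining this with Step 1 and $q\ge3$, we obtain for $g_2$ and small $\epsilon$
\begin{equation*}
\Delta r^2-5|\nabla r|^2\ge\tfrac12,\qquad |\nabla r|\le1\qquad\text{on }\{r\le r_0\}.\tag{5.3}
\end{equation*}

\smallskip
\emph{Step 3: removing the error.} Put $u=\rho^2+r^2$ and
$$\psi=a\rho^{3/2}u^{-1/4}\big(1-\chi(r/r_0)\big),$$
so that $0\le\psi\le a\rho$. On $\{r\le r_0\}$, (5.3) gives
$$-\Delta\psi\ge\tfrac14a\rho^{3/2}u^{-5/4}\big(\Delta r^2-5|\nabla r|^2\big)\ge\tfrac18a\rho^{3/2}u^{-5/4},
\qquad |\nabla\psi|^2\le a^2\rho^{5/2}u^{-5/4}.$$
If $16m^2a\rho\le1$, it follows that
\begin{equation*}
-\Delta\psi-m^2|\nabla\psi|^2\ge\tfrac1{16}a\rho^{3/2}u^{-5/4}\qquad\text{on }\{r\le r_0\}.\tag{5.4}
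\end{equation*}
The right side is positive, and it is at least $a/(120\rho)$ on $\{r\le2\rho\}$. Take $a=120C$, with $C$ as in (5.2). On $\{r\ge r_0\}$, the function $\psi$ tends to $0$ in $C^2$ as $\rho\to0$.

On $B'=X\times S^2$, consider
$$g'=e^{2\psi}g_2+\sigma^2e^{-(m-1)\psi}g_{S^2}.$$
We apply the formulas for a conformal change and a warped product (\cite[1.159 and 9.106]{Be}). Since $\dim X=m+1$, the Hessian terms cancel, and
$$\Ric_{g'}|_{TX}=\Ric_{g_2}-(\Delta\psi)\,g_2-\tfrac{m^2-1}{2}\,d\psi\otimes d\psi .$$
By (5.2) and (5.4), this is at least $-(\kappa+1)g'$ for small $\rho$. The mixed terms vanish, and the Ricci curvature along $S^2$ is positive once $\sigma$ is small.

\smallskip
\emph{Step 4: distances.} Since $v\le1$, $\psi\ge0$ and $|g_1-g|\le C\rho$, the projection to $(B,g)$ is $2$-Lipschitz.

By general position and compactness, there is $\rho_1>0$ such that any two points of $\{r\ge r_0\}\subset B$ are joined by a curve in $\{r\ge\rho_1\}$ of length $\le\diam(B)+\frac14$. Every other point of $X$ is joined radially to $\{r=r_0\}$ by a curve of length $\le r_0+o(1)$. The circles and the spheres $S^2$ are small, and $\psi\le a\rho$. So $\diam(B')\le\diam(B)+1$ when $\rho,\epsilon,\sigma$ are small.
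\end{proof}

\begin{stmt}{Lemma 5.5}
Let $B$ be a compact Riemannian manifold of dimension $m\ge4$, let $Y$ be the $2$-skeleton of a triangulation of $B$, and let $b\ge0$. After at most $m-1$ applications of Lemma 5.1, one obtains a manifold $B'$ with a map
$$\phi:B'\longrightarrow Y'=Y\vee S^2_1\vee\dots\vee S^2_b$$
such that $\phi$ induces the natural isomorphism on $\pi_1$, and $\phi_*\pi_2(B')$ contains the class of every $S_a^2$.
\end{stmt}

\begin{proof}
Suppose that we have a manifold $B_j$ with a map to the $j$-skeleton of $B$, where $j\ge3$. Initially $j=m$ and the map is the identity. Make the map transverse to the barycenters of the $j$-simplices, and let $\Sigma$ be their preimage. It has codimension $j$ and trivial normal bundle.

Radial projection in the $j$-simplices maps the complement of $\Sigma$ to the $(j-1)$-skeleton. Apply Lemma 5.1 to $\Sigma$, or do nothing if $\Sigma$ is empty. The resulting manifold $B_{j-1}$ maps to the $(j-1)$-skeleton, and the induced map on $\pi_1$ is unchanged. After $m-2$ steps we have a map $B_2\to Y$.

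If $b>0$, deform this map so that it sends $b$ disjoint discs $D_a\subset B_2$ to the wedge point. Let $\Sigma_a\subset D_a$ be a standard sphere of codimension $3$. The complement of $\Sigma_a$ in the sphere $D_a/\partial D_a$ is homotopy equivalent to a linking $2$-sphere, which we identify with $S_a^2$. This defines a map $B_2\setminus\bigcup_a\Sigma_a\to Y'$ that sends the linking spheres to the $S_a^2$ with degree one.

Apply Lemma 5.1 once more, to $\bigcup_a\Sigma_a$. The linking spheres lift to $B'$ because $B'\to W$ has a section.
\end{proof}

\begin{proof}[Proof of Theorem 0.8]
Let $B$ exhibit $\Gamma$ as $\kappa$-bounded. Write $A=L/L'$, and let $l'_1,\dots,l'_b$ be a basis of $L'$. Apply Lemma 5.5 to get $\phi:B'\to Y'$. By Lemma 5.1, the dimension, lower Ricci bound and diameter of $B'$ are controlled by $\kappa$. So is the Lipschitz constant of a map $f:B'\to B_0$ inducing $\Gamma\to\Lambda$.

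\smallskip
\emph{The bundle.} After collapsing a maximal tree, we may regard $Y$ as the complex of a presentation $\Gamma=\langle x_i\mid w_k\rangle$. Let $F$ be the free group on the $x_i$. Choose lifts $x_i'\in\Gamma'$. Each $w_k(x')$ lies in $A$, and we choose a lift $l_k\in L$ of it.

Let $T=(L\otimes\R)/L$. We define a $T$-bundle $E\to Y'$ with structure group $T\rtimes GL(L)$. Over the $1$-skeleton it is the flat bundle given by the action of $F$ on $L$, and there its fundamental group is $L\rtimes F$.

The monodromy along $w_k$ is trivial. Over the $k$-th $2$-cell we glue in $D^2\times T$, translating along a loop in $T$ so that the relation imposed is $w_k=l_k$. Over $S_a^2$ we take the principal bundle with clutching class $l_a'$. By van Kampen's theorem,
$$\pi_1(E)=(L\rtimes F)\big/\langle\!\langle\, w_kl_k^{-1},\ l_a'\,\rangle\!\rangle .$$
This group is an extension of $\Gamma$ by a quotient of $A$, and it maps to $\Gamma'$ compatibly with $A$ and $\Gamma$. Hence it is isomorphic to $\Gamma'$.

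Let $E'=\phi^*E$, which we may take to be a smooth bundle over $B'$. The image of the boundary map $\pi_2(B')\to L$ contains every $l_a'$. So $\pi_1(E')$ is also an extension of $\Gamma$ by a quotient of $A$, and $\pi_1(E')\to\pi_1(E)=\Gamma'$ is an isomorphism.

\smallskip
\emph{Smoothing $f$.} In the rest of the proof, $C$ depends only on $B_0$, $L$ and $\kappa$. Fix an embedding of $B_0$ in a Euclidean space, and let $f_t$ be obtained by applying the heat semigroup of $B'$ to the coordinates of $f$. For $t\le1$,
$$|df_t|\le C,\qquad |f_t-f|\le C\sqrt t,\qquad |\Delta f_t|\le C/t .$$
The first bound follows from the Bochner formula, and the second from Laplacian comparison for the squared distance. The third follows from the Li--Yau inequality \cite{LY}, applied to a large constant plus or minus each coordinate.

Fix $t$ small, and compose $f_t$ with the nearest point projection to $B_0$. This gives a map homotopic to $f$. We may therefore assume that $f$ is smooth and $|df|+|\Delta f|\le C$.

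\smallskip
\emph{The metric.} On the flat vector bundle over $B_0$ with fiber $L\otimes\R$, fix a fiber metric for which $L$ has covolume one. Let $\beta$ be its pullback by $f$. In flat trivializations pulled back from a fixed finite cover of $B_0$ by discs, $\beta$ is a matrix-valued function with
$$\det\beta=1,\qquad |\beta|+|\beta^{-1}|+|d\beta|+|\Delta\beta|\le C .$$

Choose any connection on $E'$, given locally by an $(L\otimes\R)$-valued $1$-form $\omega$ on $B'$. With $y$ the fiber coordinate and $z=\epsilon y$, put
$$g_\epsilon=g_{B'}+\epsilon^2\beta(dy+\omega,dy+\omega)=g_{B'}+\beta(dz+\epsilon\omega,dz+\epsilon\omega).$$
As $\epsilon\to0$, the curvature of $g_\epsilon$ converges uniformly to that of the local model $g_{B'}+\beta(dz,dz)$. Since $\det\beta=1$, the Ricci tensor of this model has horizontal and vertical parts
$$\Ric_{B'}-\tfrac14\operatorname{tr}\big(\beta^{-1}d\beta\otimes\beta^{-1}d\beta\big),\qquad
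-\tfrac12\Big(\Delta\beta-\sum_i(e_i\beta)\beta^{-1}(e_i\beta)\Big),$$
where $\{e_i\}$ is an orthonormal frame of $B'$. It has no mixed part.

Thus, for small $\epsilon$, we have $\Ric_{E'}\ge-C$ and $\diam(E')\le\diam(B')+1$. The composition $E'\to B'\to B_0$ is $C$-Lipschitz, and $\dim E'=\dim B'+\operatorname{rank}L$. Hence $\Gamma'$ is $\kappa'$-bounded, with $\kappa'$ depending only on $B_0$, $L$ and $\kappa$.
\end{proof}

\section{The Index Bound in the Nilpotency Conjecture}

\begin{proof}[Proof of (0.5.1)]
Let $\alpha=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T^2=\R^2/\Z^2$. For $j\in\Z$, let $T_j\subset T^2$ be the circle subgroup in the direction $\alpha^je_1$.

Let $P$ be $\R\times S^2$ with a small open disc $D_0$ and all its integer translates $D_j$ removed. In $P\times T^2$, collapse the orbits of $T_j$ over $\partial D_j$. The result is a smooth $5$-manifold $\tilde M$ without boundary. It is simply connected, because $P$ is simply connected and $e_1,\alpha e_1$ generate $\Z^2$.

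The translations of $T^2$ and the map $(x,y)\mapsto(x+1,\alpha y)$ define a smooth, proper and cocompact action of $T^2\rtimes_\alpha\Z$ on $\tilde M$. Its nontrivial isotropy groups are the circles $T_j$. Fix an invariant metric with $|\sec|\le1$, and let $d=\diam(\tilde M/\Z)$.

For infinitely many primes $p$, the characteristic polynomial $x^2-3x+1$ of $\alpha$ has a root $\lambda$ mod $p$. A corresponding eigenvector spans an $\alpha$-invariant subgroup $C_p\subset T^2$ of order $p$. Since $e_1$ is not an eigenvector mod $p$, the group $C_p$ meets $T_0$ trivially, and hence it meets every $T_j$ trivially.

Therefore $\Gamma_p=C_p\rtimes\Z\cong\Z_p\rtimes_\lambda\Z$ acts freely on $\tilde M$. The quotient $M_p=\tilde M/\Gamma_p$ satisfies $|\sec|\le1$ and $\diam(M_p)\le d$. Since $\Gamma_p$ is virtually cyclic, $h(M_p)=0$.

A subgroup of $\Gamma_p$ of index $k<p$ contains $C_p$, so it equals $C_p\rtimes k\Z$. It is nilpotent only if $\lambda^k=1$, and then $p$ divides the nonzero integer $\det(\alpha^k-I)$. For each $k$ this happens for only finitely many $p$. So the least index of a nilpotent subgroup of $\Gamma_p$ tends to infinity.

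For $n>5$, take the product with a fixed flat torus.
\end{proof}

\begin{proof}[Proof of (0.5.2)]
By Theorem 0.3, $\pi_1(M)=G/K$ for one of finitely many models $(G,H)$. If $\pi_1(M)$ is virtually nilpotent, then so is $G/H$, and hence $G$ is virtually polycyclic. By Mal'cev's theorem (\cite[Chapter 2]{Se}), $G$ has a subgroup of finite index whose commutator subgroup is nilpotent. Its image in $\pi_1(M)$ is the required subgroup, and its index is bounded in terms of the model.
\end{proof}

\end{document}
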